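\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\rg}{\operatorname{rg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\mf}{\mathfrak}

\title[Stable Yang-Mills blowup without symmetry]{Stable blowup without symmetry for the hyperbolic Yang-Mills equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
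The Yang-Mills equations on $\R^{1+d}$, $d\geq5$, have an explicit self-similar blowup solution, which is known to be stable under equivariant perturbations. We remove the symmetry assumption. For all but finitely many $d$, we prove that this solution is asymptotically stable under arbitrary small perturbations, modulo Poincar\'e and gauge transformations, and we determine the asymptotics of the spectral gap. We also show that the statement is false for $d=5$. In that dimension the explicit solution can be deformed into new, non-equivariant self-similar solutions.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $A=A_\mu dx^\mu$ be a 1-form on Minkowski space $\R^{1+d}$ with values in $\mf g=\mf{so}(d)$. Write $D_\mu=\partial_\mu+[A_\mu,\cdot]$ and $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu]$. The hyperbolic Yang-Mills equations are
\begin{equation}\label{YM}
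\mc E(A)_\nu:=D^\mu F_{\mu\nu}=0.
\end{equation}
We work in the temporal gauge $A_0=0$. The Cauchy data $A[0]:=(A,\partial_tA)|_{t=0}$ are then subject to the Gauss constraint $D^j\partial_tA_j=0$. Eq.~\eqref{YM} is invariant under $A\mapsto\la^{-1}A(\cdot/\la)$, and it is energy-supercritical for $d\geq5$.

In this range there is an explicit self-similar solution, found by Bizo\'n \cite{Biz02} for $d=5$ and by Biernat and Bizo\'n \cite{BB15} in general. With $v\wedge v':=vv'^{\top}-v'v^{\top}$, it reads
\begin{equation}\label{BB}
A^*=u\,x\wedge dx,\qquad u=\frac{\alpha_d}{\beta_dt^2+|x|^2},
\end{equation}
where
\[
\alpha_d=2+2\sqrt{\tfrac{d-4}{3(d-2)}},\qquad \beta_d=\tfrac13\Big(2d-8+\sqrt{3(d-2)(d-4)}\Big).
\]
Connections of the form $f(t,|x|)\,x\wedge dx$ are called \emph{equivariant}, and for them \eqref{YM} is a single radial wave equation. Glogi\'c \cite{Glo22} proved that $A^*$ is stable in this class for odd $d\geq5$. The result has since been extended to every $d\geq5$ and to larger spacetime regions \cite{DO23,Glo23,DO24}, always within the equivariant class.

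The natural question is whether $A^*$ is asymptotically stable for the full system in every dimension $d\geq5$. We show that the answer is yes for all large $d$, and no for $d=5$.

A general perturbation excites the symmetries of \eqref{YM}. For small $p=(\mb v,Z)\in\R^d\times\mf g$, let $A^p$ be obtained from $A^*$ by a Lorentz boost of rapidity $\mb v$, a return to the temporal gauge, and conjugation by $e^Z$; see Sec.~\ref{Sec:Family}. We set $A^p_{T,X}(t,x):=A^p(t-T,x-X)$ and denote its curvature by $F^p_{T,X}$. For $0\leq\kappa<1$ let
\[
\Omega_{T,X}:=\{(t,x):0\leq t\leq T+\kappa|x-X|,\ t+|x|\leq2\}\setminus\{(T,X)\}.
\]
If $(T,X)$ is close to $(1,0)$, this region contains the backward lightcone of $(T,X)$, and for $\kappa>0$ it reaches past the time $T$.

\begin{theorem}\label{Thm:Main}
There exist $d_0$ and numbers $\omega_d>0$, $d\geq d_0$, with the following property. Let $d\geq d_0$, $0<\omega<\omega_d$, $0\leq\kappa<1$, and let $k\geq k_0(d)$ be an integer. Then there are $\varepsilon_0,C>0$ such that for all smooth data $A[0]$ on $\overline{\B^d_3}$ that satisfy the Gauss constraint and
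\[
\varepsilon:=\|A[0]-A^0_{1,0}[0]\|_{H^{k+1}\times H^k(\B^d_3)}\leq\varepsilon_0,
\]
there are $T,X,p$ with $|T-1|+|X|+|p|\leq C\varepsilon$ for which the following hold.
\begin{itemize}
\item[(1)] The data have a unique smooth temporal gauge evolution $A$ on $\Omega_{T,X}$.
\item[(2)] For $0\leq j\leq k$ and $0\leq t<T$, with norms taken over $|x-X|<T-t$,
\[
\|(A-A^p_{T,X})(t)\|_{\dot H^j}+(T-t)\|(F-F^p_{T,X})(t)\|_{\dot H^j}\leq C\varepsilon\,(T-t)^{\frac d2-1-j+\omega}.
\]
\item[(3)] On all of $\Omega_{T,X}$, with $\varrho=|t-T|+|x-X|$,
\[
\varrho\,|A-A^p_{T,X}|+\varrho^2|F-F^p_{T,X}|\leq C\varepsilon\varrho^{\omega}.
\]
In particular, the curvature blows up at $(T,X)$.
\end{itemize}
The number $\omega_d$ is the spectral gap of the linearized flow, and $d\,\omega_d\to\omega_*$ as $d\to\infty$, where $\omega_*\approx4.1$ is given by \eqref{omega*}.
\end{theorem}

The 4-form $\tr(F\wedge F)$ of $A^*$ is $O(d)$-invariant and therefore zero. Hence it vanishes for every image of $A^*$ under Poincar\'e and gauge transformations.

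\begin{theorem}\label{Thm:Five}
Let $d=5$ and $k\in\mathbb N$. There is a family $A^{(s)}$, $|s|<s_0$, of smooth self-similar temporal gauge solutions of \eqref{YM} on $\{t<0,\ |x|\leq3|t|\}$ such that $A^{(0)}=A^*$, the map $s\mapsto A^{(s)}[-1]$ is analytic into $H^{k+1}\times H^k(\B^5_3)$, and
\[
\tr(F^{(s)}\wedge F^{(s)})\not\equiv0\quad\text{for }s\neq0.
\]
Consequently, the assertion of Theorem \ref{Thm:Main} is false for $d=5$, for every choice of $k$ and $\omega>0$.
\end{theorem}

\begin{remark}
No symmetry is hidden in the Gauss constraint. Any small smooth perturbation of the data can be made to satisfy it by adding to $\partial_tA_j$ a term $D_j\phi$, where $\phi$ solves a Dirichlet problem.
\end{remark}

\begin{remark}
The threshold $d_0$ comes from a compactness argument and is not computed. The dimensions $6\leq d<d_0$ remain open, as does the stability of the enlarged family of profiles for $d=5$. Largeness of $d$ is used only in Proposition \ref{Prop:Spec}. We do not optimize $k$, which is larger than in the equivariant results.
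\end{remark}

\subsection{History of the problem and related results}
Self-similar blowup for \eqref{YM} goes back to Cazenave, Shatah and Tahvildar-Zadeh \cite{CST98}. Biernat and Bizo\'n \cite{BB15} conjectured that \eqref{BB} describes generic equivariant blowup. This large data conjecture is not addressed here. Other equivariant profiles are studied in \cite{Biz02,BGW26}.

Equivariant stability for $d=5$ is due to Donninger \cite{Don14} and Costin, Donninger, Glogi\'c and Huang \cite{CDGH16}. Glogi\'c \cite{Glo22} solved the equivariant spectral problem in all dimensions and deduced stability in lightcones for odd $d$. He later proved global-in-space stability for all $d\geq5$ \cite{Glo23}. Donninger and Ostermann \cite{DO23,DO24} reached regions of the form $t<T+\kappa|x|$, on which our $\Omega_{T,X}$ is modelled.

Outside symmetry, the closest result concerns wave maps. Donninger and Moscatelli \cite{DM26b} proved stability of the explicit self-similar wave map, based on the mode stability results of \cite{WKD25,DM26a}. There, the spectral problem decouples into scalar ODEs. For Yang-Mills fields, separation of variables leaves coupled systems. Greilhuber and Wallauch \cite{GW26} recently treated such systems for the Yang-Mills heat flow on $\R^5$, where the linearization is self-adjoint. The hyperbolic problem is not self-adjoint, and we know of no earlier stability result for $A^*$ outside equivariance.

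Self-similar solutions are related to Yang-Mills connections on hyperbolic space. The Dirichlet problem for these was studied by Usula \cite{Usu20}, and the obstruction to smoothness at the boundary by Gover, Latini, Waldron and Zhang \cite{GLWZ23}. On a four-dimensional boundary that obstruction is the Yang-Mills equation of the boundary connection. This is the mechanism behind Theorem \ref{Thm:Five}, although our proof does not rely on their theorems.

\subsection{Overview of the paper and sketch of the proofs}
In Sec.~\ref{Sec:Sim} we write \eqref{YM} as a symmetric hyperbolic system in similarity variables. At high regularity its linearized flow is quasi-compact, an idea we take from \cite{MRRS22,DM26b}.

Sec.~\ref{Sec:Spec} contains the main step. We decompose the unstable spectral subspace under $SO(d)$, rescale the radius by $\sqrt{d-2}$, and let $d\to\infty$. Limits of this kind are familiar in general relativity \cite{EST13}. An estimate on Taylor coefficients gives compactness, uniformly in the representation and in the eigenvalue. The limiting system is parabolic, with the radius in the role of time, and it is triangular. We find all its unstable solutions by means of Darboux transformations and three-term recurrences, adapting tools from \cite{CDGH16,Glo22}. Besides the symmetry modes, the limit has one neutral mode, which describes an ellipsoidal deformation of the profile. A Green identity along a complex contour shows that for finite $d$ its eigenvalue is $-(\omega_*+o(1))/d$.

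The nonlinear argument in Secs.~\ref{Sec:Lin} and \ref{Sec:Contr} is the Lyapunov-Perron scheme of \cite{Don14,Glo22,DM26b}. In Sec.~\ref{Sec:Five} we prove Theorem \ref{Thm:Five}. For $d=5$ the restriction of $A^*$ to the lightcone is the sum of an instanton and an anti-instanton on $\Sp^4$, and we move one of them while keeping the other fixed.

\subsection{Notation and conventions}
The metric has signature $(-,+,\dots,+)$, Latin indices are spatial, and $\B^d_R$ is the ball of radius $R$ about the origin. We put
\[
m:=d-2,\qquad r:=|x|,\qquad\theta:=x/r,\qquad\vt:=r\partial_r.
\]
The matrices $e_i\wedge e_j$, $i<j$, are orthonormal in $\mf g$. For spectral theory all spaces are complexified. The group $SO(d)$ acts on $\mf g$-valued forms by rotating and conjugating simultaneously, and this action fixes $A^*$. We write $a\lesssim b$ for $a\leq Cb$. In Sec.~\ref{Sec:Spec} such constants are independent of $d$.

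\section{Similarity variables and well-posedness in cones}\label{Sec:Sim}

\subsection{Similarity variables}
In the temporal gauge, \eqref{YM} is equivalent to the system
\begin{equation}\label{Sys}
\partial_tA_j=E_j,\qquad\partial_tE_j=D^iB_{ij},\qquad\partial_tB_{ij}=D_iE_j-D_jE_i
\end{equation}
for $U=(A,E,B)$, $B_{ij}=-B_{ji}$, together with the constraints $B_{ij}=F_{ij}$ and $D^jE_j=0$. The constraints propagate, because \eqref{Sys} implies
\begin{equation}\label{Constr}
\partial_t(B_{ij}-F_{ij})=0,\qquad\partial_t(D^jE_j)=\tfrac12[B_{ij},F^{ij}].
\end{equation}
The principal part of \eqref{Sys} is $\partial_t-\Gamma^j\partial_j$, with constant symmetric matrices satisfying $|\Gamma^j\xi_j|\leq|\xi|$. The other terms contain no derivatives. Set
\[
\tau=\log\frac{T}{T-t},\qquad\xi=\frac{x-X}{T-t},\qquad\Psi=\big((T-t)A,(T-t)^2E,(T-t)^2B\big).
\]
Then \eqref{Sys} becomes
\begin{equation}\label{Evol}
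\partial_\tau\Psi=\mb L_0\Psi+\mb F(\Psi),\qquad\mb L_0=(\Gamma^j-\xi^j)\partial_j,
\end{equation}
where $\mb F$ is a polynomial of degree two. We denote its quadratic part by $\mb N$.

\subsection{Functional set-up}
Let $\mc H^k:=H^k(\B^d_R)$, where $R=2$ in Sec.~\ref{Sec:Stab} and $R=3$ in Sec.~\ref{Sec:Five}. If $U$ solves $\partial_tU=\Gamma^j\partial_jU$ and $U(0)$ extends $\Phi$, we put $\mb S_0(\tau)\Phi(\xi):=U(1-e^{-\tau},e^{-\tau}\xi)$. By finite speed of propagation this does not depend on the extension. It defines a strongly continuous semigroup on $\mc H^k$, whose generator realizes $\mb L_0$. The local energy inequality gives
\begin{equation}\label{Free}
\|\mb S_0(\tau)\Phi\|_{\dot H^j}\leq e^{(\frac d2-j)\tau}\|\Phi\|_{\dot H^j},\qquad0\leq j\leq k.
\end{equation}
For $k>d/2$ the space $H^k$ is an algebra with tame product estimates. Hence \eqref{Evol} is locally well-posed, and smoothness persists as long as the $\mc H^k$ solution exists.

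\begin{lemma}\label{Lem:Ess}
Let $V\in H^k(\B^d_R)$ be matrix-valued, with $k\geq\frac d2+\|V\|_{L^\infty}+2$, and let $\sigma>-1$. The spectrum of $\mb L_0+V$ on $\mc H^k$ in $\Re\la\geq\sigma$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the kernel of the associated Riesz projection, the semigroup generated by $\mb L_0+V$ has growth bound less than $\sigma$. If $V\in H^{k+1}$, the range of this projection lies in $\mc H^{k+1}$.
\end{lemma}

\begin{proof}
By the Leibniz rule and interpolation,
\[
\|V\Phi\|_{\dot H^k}\leq\|V\|_{L^\infty}\|\Phi\|_{\dot H^k}+C\|\Phi\|_{H^{k-1}}\leq(\|V\|_{L^\infty}+1)\|\Phi\|_{\dot H^k}+C'\|\Phi\|_{L^2}.
\]
From \eqref{Free}, Duhamel's formula and Gronwall's inequality, the semigroup satisfies
\[
\|\mb S(\tau)\Phi\|_{\dot H^k}+\|\mb S(\tau)\Phi\|_{L^2}\leq e^{-\tau}\|\Phi\|_{\dot H^k}+C_\tau\|\Phi\|_{L^2}.
\]
Since $\mc H^k\subset L^2$ is compact, the last term is an arbitrarily small multiple of $\|\Phi\|_{H^k}$ on a suitable subspace of finite codimension. So the essential growth bound is at most $-1$. To the right of any number exceeding that bound, the spectrum of a generator is finite and has a Riesz projection of finite rank. Moreover, the growth bound is the larger of the essential growth bound and the spectral bound \cite[Corollary IV.2.11]{EN00}. This gives the first two claims.

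If $V\in H^{k+1}$, the resolvents on $\mc H^k$ and $\mc H^{k+1}$ agree on $\mc H^{k+1}$ for large $\la$. By analytic continuation so do the Riesz projections. They have finite rank and $\mc H^{k+1}$ is dense in $\mc H^k$, so their ranges coincide.
\end{proof}

\subsection{The family of profiles}\label{Sec:Family}
Let $A'$ be the pull-back of $A^*$ by the boost of rapidity $\mb v$. Its components are homogeneous of degree $-1$ and smooth away from the origin, and $x^\mu A'_\mu=0$. Therefore $A'_0=-x^jA'_j/t$ and its derivatives in $x$ and $\mb v$ are $O(t^{-2})$ as $t\to-\infty$, locally uniformly in $x$. We can thus define
\[
A^p:=g^{-1}A'g+g^{-1}dg,\qquad\text{where}\quad\partial_tg=-A_0'g,\quad g|_{t=-\infty}=e^Z.
\]
This is a self-similar temporal gauge solution. It is smooth in $(p,t,x)$ away from $\{x=0,\ t\geq0\}$, and $A^0=A^*$. The corresponding triple $U^p$ gives a static solution $\Psi_p:=U^p(-1,\cdot)$ of \eqref{Evol}. Let
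\[
\mb L_p:=\mb L_0+\mb F'(\Psi_p)\quad(p\neq0),\qquad\mb L:=\mb L_0+\mb F'(\Psi_0),
\]
with the understanding that $\mb L_p$ means $\mb L$ when $p=0$. We take $k_0(d)\geq\frac d2+\|\mb F'(\Psi_0)\|_{L^\infty}+2$.

The functions $\partial_\mu U^p(-1,\cdot)$ are eigenfunctions of $\mb L_p$ with eigenvalue $1$, and the derivatives $\partial_p\Psi_p$ lie in its kernel. We call these the \emph{symmetry modes}.

They are linearly independent for small $p$. It suffices to see this at $p=0$, where by Schur's lemma we only need that none of the four families (time translation, space translations, constant gauge rotations, boosts) vanishes. For the first three this is clear from \eqref{BB}. If the boost modes vanished, the scalar $\tr(F^*_{\mu\nu}F^{*\mu\nu})$ would be Lorentz invariant in the backward lightcone. It is homogeneous and nonzero on the axis, so it would be a nonzero multiple of $(t^2-r^2)^{-2}$. This contradicts its smoothness across the cone.

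\section{Stability analysis}\label{Sec:Stab}

\subsection{Spectral analysis of $\mb L$}\label{Sec:Spec}

\begin{proposition}\label{Prop:Spec}
There exist $\delta\in(0,\frac12)$ and $d_0$ such that for $d\geq d_0$ and $k\geq k_0(d)$,
\[
\sigma(\mb L)\cap\{\Re\la\geq-\delta\}=\{1,0,-\omega_d\},
\]
where $\omega_d>0$ and $d\,\omega_d\to\omega_*$. The generalized eigenspaces of $1$ and $0$ are spanned by the symmetry modes.
\end{proposition}

By Lemma \ref{Lem:Ess}, the spectral subspace of $\mb L$ for $\Re\la\geq-\frac12$ consists of smooth functions and does not depend on $k$. Each of its elements generates a solution of the linearization of \eqref{Sys} at $A^*$ on $\{t<0,\ r\leq2|t|\}$. We call such solutions \emph{modes}. The linearized constraint quantities of a mode tend to zero as $t\to-\infty$ with $x$ fixed, so by \eqref{Constr} they vanish. A mode is therefore determined by its first component $\mf a$, a spatial 1-form, which solves the linearized equation $\mc E'\mf a=0$.

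\subsubsection{Separation of variables}
Write $A=\ms A+\ms b\,dr/r$, where $\ms A(t,r)$ is a connection and $\ms b(t,r)$ a $\mf g$-valued function on $\Sp:=\Sp^{d-1}$. The tangential, radial and time components of \eqref{YM} are
\begin{equation}\label{Polar}
\begin{gathered}
r^2\ms A_{tt}=(\vt+m-2+[\ms b,\cdot])(\vt\ms A-d_{\ms A}\ms b)-d_{\ms A}^*F_{\ms A},\\
r^2\ms b_{tt}=d_{\ms A}^*(\vt\ms A-d_{\ms A}\ms b),\qquad(\vt+m+[\ms b,\cdot])\ms b_t=d_{\ms A}^*\ms A_t.
\end{gathered}
\end{equation}
For $A^*$ we have $\ms b=0$ and $\ms A=(1-w)\Theta$, where $\Theta:=\theta\wedge d\theta$ and $w:=1-r^2u$.

Over $\Sp$ we split $\mf g=\mf m\oplus\mf h$, with $\mf m=\theta\wedge T\Sp$ and $\mf h=\Lambda^2T\Sp$. The connection $\nabla:=d+[\Theta,\cdot]$ is the Levi-Civita connection on both summands, and $\Theta$ is parallel. With $e_j$ an orthonormal frame on $\Sp$, define
\[
\ms T\phi:=[\Theta,\phi],\qquad\ms D:=\nabla-w\ms T,\qquad Q:=\ms T^*\ms T,\qquad(\Sigma a)_k:=\sum_j[e_j\wedge e_k,a_j].
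\]
The bundle $T^*\Sp\otimes\mf g$ splits into six summands, labelled by partitions, on which $Q$ and $\Sigma$ are the following scalars.
\begin{equation}\label{Table}
\begin{array}{c|ccc|ccc}
&\multicolumn{3}{c|}{T^*\Sp\otimes\mf m}&\multicolumn{3}{c}{T^*\Sp\otimes\mf h}\\
&(0)&(1,1)&(2)&(1)&(1,1,1)&(2,1)\\\hline
Q&m&m&m&2&2&2\\
\Sigma&-m&-1&1&1-m&-2&1
\end{array}
\end{equation}
Indeed, $[\theta\wedge e_k,\theta\wedge v]=v\wedge e_k$ for $v\in T\Sp$ and $[\theta\wedge e_k,Z]=-\theta\wedge Ze_k$ for $Z\in\mf h$, which gives $Q$. The Casimir operator of $SO(d-1)$ on the fibre is $m+(2m-Q)+2\Sigma$, and its values $0,\ 2m-2,\ 2m+2,\ m,\ 3m-6,\ 3m$ give $\Sigma$.

The curvature of $(1-w)\Theta$ is $(1-w^2)e_j\wedge e_k$. Writing $d_w$ for the exterior derivative of this connection, the linearization of $\ms A\mapsto d_{\ms A}^*F_{\ms A}$ is
\begin{equation}\label{J}
\ms J_w=d_w^*d_w+(1-w^2)\Sigma.
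\end{equation}
Put $\ms K:=\ms J_w+\ms D\ms D^*$. For $\mf a=a+b\,dr/r$, the linearizations of the first and last equations in \eqref{Polar} take the form
\begin{equation}\label{S}
\begin{aligned}
r^2a_{tt}&=\vt(\vt+m-2)a-\ms Ka-\ms D\psi+2\big(\ms D+(\vt w)\ms T\big)b,\\
\psi_t&=2w_t\ms T^*a,\\
(\vt+m)b&=\psi+\ms D^*a,
\end{aligned}
\end{equation}
where the third line defines $\psi=r^2D^j\mf a_j$. Conversely, a smooth form $\mf a$ satisfying \eqref{S} solves $\mc E'\mf a=0$. Indeed, the identity $D^\nu(\mc E'\mf a)_\nu=0$ then reduces to $\partial_r(r^{d-1}(\mc E'\mf a)_r)=0$.

For the rest of Sec.~\ref{Sec:Spec} let $d\geq11$, so that the summands in \eqref{Table} are irreducible. We use Frobenius reciprocity and the branching rule: the restriction of an irreducible representation of $SO(d)$ to $SO(d-1)$ contains exactly the interlacing highest weights, each once \cite[Ch.~8]{GW09}. It follows that the $SO(d)$-types occurring in $a$ and $b$ are partitions $\ell$ with at most four rows. With $|\ell|=\sum\ell_i$, the Casimir eigenvalue is
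\[
c=\sum_i\ell_i(\ell_i+d-2i)\leq|\ell|(|\ell|+m),
\]
and $c/m\to|\ell|$ as $d\to\infty$ for fixed $\ell$.

Let $W$ and $W'$ be the multiplicity spaces of $\ell$ in $\mf g$-valued 1-forms and functions on $\Sp$. We realize them as the images of one fixed real vector under all intertwiners. Then $\dim W\leq6$, $\dim W'\leq2$, and
\[
W=W^0\oplus W^1\oplus W^2\oplus W^3,\qquad\dim W^0,\ \dim W^1\leq1,\qquad W^i=0\ \text{ for }i>|\ell|,
\]
where $W^i$ comes from the summands in \eqref{Table} with $i$ boxes. We write $a^i$ for the components of $a\in W$. A mode has \emph{type} $\ell$ if $a$ and $b$ take values in $W$ and $W'$.

On a homogeneous bundle over $\Sp$, the operator $\nabla^*\nabla$ is the Casimir operator of $SO(d)$ minus that of the fibre. In particular $\|\nabla\|\leq\sqrt c$. The Weitzenb\"ock formula gives $\ms K=(\nabla-w\ms T)^*(\nabla-w\ms T)+m+2(1-w^2)\Sigma$, and hence
\begin{equation}\label{K}
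\ms K=c-2m+Q+w^2(Q-2\Sigma)-2w\,\ms T^*\nabla\qquad\text{on }W.
\end{equation}
Here $\ms T^*\nabla=-\sum_j[\Theta_j,\nabla_j\,\cdot\,]$. This operator is symmetric and exchanges $\mf m$-valued and $\mf h$-valued forms. Since $Q=2$ on $\mf h$, it follows that
\begin{equation}\label{Weak}
\|\ms T^*\nabla\|\leq\sqrt{2c}\qquad\text{on }W\text{ and on }W'.
\end{equation}
So for fixed $\ell$ the coupling in \eqref{K} has size $\sqrt m$, while the diagonal has size $m$.

We now rescale. Let $\hat r=r/\sqrt m$, $\hat\psi=\psi/\sqrt m$, $\hat b=\sqrt m\,b$ and $\hat{\ms K}=\ms K/m$, and let $\hat\nabla,\hat{\ms T},\hat{\ms D}$ be $\nabla,\ms T,\ms D$ divided by $\sqrt m$. Then \eqref{S} becomes
\begin{equation}\label{Shat}
\begin{gathered}
\hat r^2a_{tt}=\vt a+\tfrac1m\vt(\vt-2)a-\hat{\ms K}a-\hat{\ms D}\hat\psi+\tfrac2m\big(\hat{\ms D}+(\vt w)\hat{\ms T}\big)\hat b,\\
\hat\psi_t=2w_t\hat{\ms T}^*a,\qquad(1+\tfrac1m\vt)\hat b=\hat\psi+\hat{\ms D}^*a.
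\end{gathered}
\end{equation}

\subsubsection{The limit problem}\label{Sec:Limit}
Fix $\ell$, choose orthonormal bases of the $W^i$ and of $W'$, and let $d\to\infty$ along a sequence for which $\hat\nabla$ and $\hat{\ms T}$ converge. Within Sec.~\ref{Sec:Limit} we drop the hats, and all symbols denote limits. Thus
\[
\alpha=2+\tfrac2{\sqrt3},\qquad\beta=\tfrac{2+\sqrt3}3,\qquad\alpha^2=8\beta,\qquad3\alpha=2+6\beta,
\]
and we put
\[
q=\beta t^2+r^2,\quad y=\frac{r^2}q,\quad u=\frac\alpha q,\quad w=1-\alpha y,\quad\rho=-\frac rt,\quad\mc P=\vt-r^2\partial_t^2.
\]
By \eqref{Table} and \eqref{Weak}, $\ms T\colon W'\to W$ is a partial isometry with range $W^1$, and $\ms T^*\nabla=0$. The limit of \eqref{Shat} is
\begin{equation}\label{Lim}
\mc Pa=\ms Ka+(\nabla-w\ms T)\psi,\qquad\psi_t=2w_t\ms T^*a.
\end{equation}
By \eqref{K}, the operator $\ms K-|\ell|$ acts on $W^0,W^1,W^2,W^3$, respectively, as
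\[
2+3(w^2-1),\qquad2(w^2-1),\qquad w^2-1,\qquad-2.
\]
Note that $w^2-1=-2\alpha y+8\beta y^2$. A direct computation gives
\begin{equation}\label{Background}
\mc Pu=(w^2+w-2)u,\qquad\mc Pu_t=3(w^2-1)u_t.
\end{equation}

\begin{lemma}\label{Lem:Scalar}
Let $(\nu,V_1,V_2)$ be one of $(0,2\alpha,8)$, $(-1,4+4\beta,8)$, $(-1,\frac83,0)$. Suppose that $f=(-t)^{-\mu}\tilde f(\rho)$, with $\tilde f$ meromorphic near $0$, solves
\[
\mc Pf=\big(-V_1y+\beta V_2y^2-\nu(\nu-1)\rho^2\big)f.
\]
If $\Re\mu+\nu\geq2$, then $f=0$.
\end{lemma}

\begin{proof}
Suppose $f\neq0$. The potential is even and $O(\rho^2)$. So the even and odd parts of $\tilde f$ solve the equation separately, and the leading power of a nonzero solution is $\rho^0$. Hence there is a convergent expansion
\[
f=\sum_{n\geq0}f_n\phi_n,\qquad\phi_n=(-t)^\nu q^{-(\mu+\nu)/2}y^n,\qquad f_0\neq0.
\]
With $z_n=\mu+\nu+2n$ we have
\[
\big(\mc P+\nu(\nu-1)\rho^2\big)\phi_n=2n\phi_n-z_n\big(1+\beta(z_n+1-2\nu)\big)\phi_{n+1}+\beta z_n(z_n+2)\phi_{n+2}.
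\]
Therefore, with $f_{-1}=0$ and $P(z):=z\big(1+\beta(z+1-2\nu)\big)-V_1$,
\[
2(n+1)f_{n+1}=P(z_n)f_n-\beta\big(z_n(z_n-2)-V_2\big)f_{n-1}.
\]
In all three cases $P(-3)<0<P(2)$, and in the third case also $P(1)>0$. So $P=\beta(z-z_+)(z-z_-)$ with $z_-<-3$ and $z_+<2$, where $z_+<1$ if $V_2=0$. As $\Re z_n\geq2n+2$, we get $P(z_0)\neq0$ and
\[
|P(z_n)|\geq2\beta n(2n+5)\geq16n\qquad(n\geq1).
\]
For $\Re z\geq4$ we also have $\beta|z(z-2)-V_2|\leq2|P(z-2)|$. If $V_2=8$, this follows from $|z-4||z+2|\leq2|z-4||z+1|$. If $V_2=0$, it follows from $|z-2||z|\leq2|z-3||z+1|$.

Let $\sigma_n=2(n+1)f_{n+1}/f_n$, so that $\sigma_0=P(z_0)$. If $|\sigma_{n-1}|\geq\frac12|P(z_{n-1})|$, the recurrence gives
\[
|\sigma_n|\geq|P(z_n)|-\frac{4n|P(z_{n-1})|}{|\sigma_{n-1}|}\geq|P(z_n)|-8n\geq\tfrac12|P(z_n)|.
\]
By induction $|f_{n+1}/f_n|\to\infty$, which contradicts convergence.
\end{proof}

Call a function \emph{admissible} if it is a finite sum of terms $(-t)^{-\la}\log^i(-t)\tilde f(\rho)$, where $\Re\la\geq0$, $\tilde f$ is holomorphic near $0$, and $\tilde f(0)=0$. Admissible functions tend to zero as $t\to-\infty$ with $r$ fixed.

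\begin{lemma}\label{Lem:Limit}
Let $(a,\psi)$ be an admissible solution of \eqref{Lim}. Assume that
\begin{itemize}
\item[(i)] if $|\ell|\in\{1,2\}$, the coefficient of $r^{|\ell|}$ in $a^1(-1,r)$ vanishes;
\item[(ii)] if $|\ell|\in\{0,1\}$, the coefficient of $r^{|\ell|+2}$ in $a^0(-1,r)$ vanishes.
\end{itemize}
Then $a=0$ and $\psi=0$.
\end{lemma}

\begin{proof}
The equation of Lemma \ref{Lem:Scalar} is scale invariant. So that lemma also applies to finite sums with logarithms, by taking the coefficient of the highest power of the logarithm for each $\mu$.

Let $\mc Df:=u_t\,\partial_t(f/u_t)$. The second identity in \eqref{Background} gives the Darboux relation
\begin{equation}\label{Darboux}
\mc D\big(\mc P-3(w^2-1)\big)=\big(\mc P-3(w^2-1)-Y\big)\mc D,
\end{equation}
where $Y=2r^2\partial_t^2\log u_t=-2\rho^2+8\beta y-16\beta y^2$.

\emph{The component $a^1$.} The part of $\psi$ in $\ker\ms T$ is independent of $t$, hence zero. If $W^1=0$ this gives $\psi=0$. Otherwise $|\ell|\geq1$, and $v=r^{-|\ell|}\ms T^*a$ and $\varphi=r^{-|\ell|}\psi$ satisfy the closed system
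\begin{equation}\label{vphi}
\mc Pv=2(w^2-1)v-w\varphi,\qquad\varphi_t=2w_tv.
\end{equation}
Differentiating in $t$, we find
\[
\big(\mc P-3(w^2-1)\big)v_t=(1-w^2)v_t+w_t(2wv-\varphi),\qquad(2wv-\varphi)_t=2wv_t.
\]
Since $w_t=-r^2u_t$, the operator $\mc D$ maps the right-hand side of the first equation to $(1-w^2)\mc Dv_t$. By \eqref{Darboux}, $g=\mc Dv_t$ solves
\[
\mc Pg=\big(2(w^2-1)+Y\big)g=\big(-\tfrac83y-2\rho^2\big)g.
\]
Its exponents are $\mu=\la+|\ell|+2$, so $g=0$ by the third case of Lemma \ref{Lem:Scalar}. Integrating from $t=-\infty$ gives $v=\gamma(r)u$ and $\varphi=-\gamma(r)r^2u^2$. By \eqref{vphi} and \eqref{Background}, $\gamma$ is constant. The function $r^{|\ell|}u$ has $\la=2-|\ell|$, so $\gamma=0$ by admissibility if $|\ell|\geq3$, and by (i) otherwise. Thus $a^1=0$ and $\psi=0$, and the other components decouple.

\emph{The component $a^0$.} The function $f=r^{-|\ell|-2}a^0$ solves $\mc Pf=3(w^2-1)f$. By \eqref{Darboux}, $\mc Df$ falls under the second case of Lemma \ref{Lem:Scalar}, with $\mu=\la+|\ell|+3$. So $\mc Df=0$, and the equation forces $f$ to be a constant multiple of $u_t$. This corresponds to $\la=1-|\ell|$, and $f=0$ by admissibility or by (ii).

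\emph{The component $a^2$.} Here $|\ell|\geq2$. The function $r^{-|\ell|}a^2$ falls under the first case of Lemma \ref{Lem:Scalar}, with $\mu=\la+|\ell|$, and so it vanishes.

\emph{The component $a^3$.} Here $|\ell|\geq3$, and $f=r^{2-|\ell|}a^3$ solves $\mc Pf=0$ with $\mu=\la+|\ell|-2$. A nonzero homogeneous solution has the form $(-t)^{-\mu}\sum f_n\rho^{2n}$, with $f_0\neq0$ and $2(n+1)f_{n+1}=(\mu+2n)(\mu+2n+1)f_n$. Since $\Re\mu\geq1$, this series diverges. Hence $a^3=0$.
\end{proof}

\subsubsection{Compactness}
On the polar components of modes, $\mb L$ acts as $\mc S:=-t\partial_t-\vt$. Let $\rho=-\hat r/t$. For a power series $f=\sum f_j\rho^j$ put $\|f\|_1:=\sum|f_j|$.

\begin{lemma}\label{Lem:Comp}
Fix $N$. For a sequence $d\to\infty$, suppose we are given a type $\ell$, eigenvalues $\la_1,\dots,\la_N$ of $\mc S$ on modes of that type with $\liminf\Re\la_i\geq0$, and a nonzero mode of type $\ell$ annihilated by $\prod_i(\mc S-\la_i)$. Then, along a subsequence, $\ell$ is constant and suitable multiples of $(a,\hat\psi)$ converge to a nonzero admissible solution of \eqref{Lim}. At $t=-1$ the convergence holds in $\|\cdot\|_1$.
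\end{lemma}

\begin{proof}
Collect the modes $\prod_{i\leq n}(\mc S-\la_i)\mf a$, $0\leq n<N$, into one vector, whose polar components we still call $a,\hat\psi,\hat b$. On this vector $\mc S$ acts as the matrix $\Lambda$ with diagonal entries $\la_i$ and ones on the superdiagonal. Thus $a(t,\hat r)=(-t)^{-\Lambda}a(\rho)$, and likewise for $\hat\psi,\hat b$. In \eqref{Shat} we may replace $-t\partial_t$ by $\vt+\Lambda$ and $\hat r^2\partial_t^2$ by $\rho^2(\vt+\Lambda)(\vt+\Lambda+1)$.

The result is a first order ODE system for $(a,\vt a,\hat\psi,\hat b)$. In the disc $|\rho|^2<\beta_d/m$, the only singularities of its coefficients are simple poles at $0$ and $\pm m^{-1/2}$. Allowing negative $r$ in $x=r\theta$, our solution is smooth on a real interval around these three points. A smooth solution is analytic at a simple pole, because formal solutions converge there and flat solutions vanish by Gronwall's inequality. So the solution is holomorphic in the whole disc. As $\beta_d/m\to\beta>1$, the norms $\|\cdot\|_1$ are finite for large $d$, and $w$ and $\vt w$ converge in this norm.

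Let $\la_{\min}=\min|\la_i|$. For $j\geq1$ we have $|(j+\Lambda)^{-1}|\lesssim(j+\la_{\min})^{-1}$. All three series vanish at $\rho=0$. The second line of \eqref{Shat} gives $\|\hat\psi\|_1\lesssim\|a\|_1$ and $\|\hat b\|_1\lesssim(1+c/m)^{1/2}\|a\|_1$. By \eqref{K} and \eqref{Weak}, the first line then reads
\[
(j+\Lambda)(j+1+\Lambda)a_j=(j+2)\big(1+\tfrac jm\big)a_{j+2}+h_{j+2},\qquad\|h\|_1\lesssim\big(1+\tfrac cm\big)\|a\|_1.
\]
The coefficient $a_j$ comes from the Taylor coefficient of $\mf a$ of degree $j-1$, which is a tensor of rank $j+2$. So $a_j\neq0$ implies $|\ell|\leq j+2$, and then $1+c/m\lesssim j+j^2/m$. Summing over $j\geq J\geq1$, we obtain
\begin{equation}\label{Tail}
\sum_{j\geq J}|a_j|\lesssim\Big(\frac1{J+\la_{\min}}+\frac1m\Big)\|a\|_1.
\end{equation}

Since the mode is nonzero, so is $a$, and we normalize $\|a\|_1=1$. For $J=\max\{1,|\ell|-2\}$ the left-hand side of \eqref{Tail} equals $1$. Hence $|\ell|+\la_{\min}\lesssim1$ for large $d$. The case $N=1$ of this bound shows that each $\la_i$ is bounded.

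Along a subsequence, then, $\ell$ is constant and $\Lambda,\hat\nabla,\hat{\ms T}$ converge. By \eqref{Tail} we may assume that $a$ converges in $\|\cdot\|_1$, and then so does $\hat\psi$. Passing to the limit in each Taylor coefficient of \eqref{Shat} gives \eqref{Lim}. The limit vector is nonzero. Its entries arise from the first one by applying polynomials in $\mc S$, so the first entry is nonzero.
\end{proof}

\subsubsection{The quadrupole eigenvalue}
For $\ell=(2)$ the limit problem has a solution with $\la=0$ that does not come from a symmetry. We now follow it to finite $d$. With $\alpha,\beta$ as in Sec.~\ref{Sec:Limit}, let
\begin{equation}\label{omega*}
\mu_n:=\sum_{i\geq0}\binom{n+i-1}{i}\frac{(-1)^i\beta^{-n-i}}{(2n+2i-1)!!},\qquad\omega_*:=2\,\frac{(6\alpha+4)\mu_3-\alpha(\alpha+6)\mu_4}{2\mu_2-\alpha\mu_3}.
\end{equation}
The series alternate and have decreasing terms. With $\beta^{-1}=6-3\sqrt3$, they give $\mu_2\approx0.15676$, $\mu_3\approx0.02459$ and $\mu_4\approx0.00279$, each with error below $10^{-5}$. So the numerator and denominator of the fraction are positive (about $0.483$ and $0.236$), and $\omega_*\approx4.1$.

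\begin{lemma}\label{Lem:Quad}
For large $d$, $\mb L$ has an eigenvalue $\la_d$ of type $(2)$, and $d\,\la_d\to-\omega_*$.
\end{lemma}

\begin{proof}
Fix a real traceless symmetric matrix $M$, normalized so that $G=\theta\wedge M\theta$ has unit norm in $L^2(\Sp)$. Consider the forms
\[
\eta_1=Mx\wedge dx,\quad\eta_2=x\wedge Mdx,\quad\eta_3=(x\cdot Mx)\,x\wedge dx,\quad\eta_4=(x\wedge Mx)\,x\cdot dx.
\]
Here $W'$ is spanned by $G$, and $W$ by the restrictions of $\eta_1,\eta_2,\eta_3$ to $\Sp$. The polynomial forms of this type are the combinations of the $\eta_i$ with coefficients polynomial in $r^2$. On $\Sp$ their radial parts are $-G,G,0,G$, and their tangential parts satisfy
\begin{equation}\label{eta}
\eta_1=\ms TG+\eta_3,\qquad\eta_2=\nabla G+\eta_3,\qquad\|\eta_3\|^2=\tfrac{2(d-1)}d,\qquad\eta_4=0.
\end{equation}
Moreover $\|\ms TG\|^2=m$ and $\|\nabla G\|^2=m+4$, and the $W^0$ component of $\nabla G$ is $-\frac d{d-1}\eta_3$. So $\hat{\ms T}G$ is a unit vector in $W^1$, and $\hat\nabla G$ tends to a unit vector in $W^2$. Write $\chi=1-w$. By \eqref{Background}, the limit problem has the solution
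\begin{equation}\label{Null}
a=\chi\,(\hat{\ms T}+\hat\nabla)G,\qquad\hat\psi=-\chi^2G,
\end{equation}
with $\la=0$. By Lemma \ref{Lem:Limit}, every admissible solution is a multiple of it.

\emph{Step 1: existence.} Let $\mc X_d$ be the space of $W$-valued even series $a=\sum_{j\geq2}a_j\rho^j$ with $\|a\|_1<\infty$ and $a_2\in\operatorname{span}(\eta_1,\eta_2)$. Given $a\in\mc X_d$ and $|\la|\leq\frac12$, solve the second line of \eqref{Shat} for $\hat\psi$ and $\hat b$, homogeneous of degree $-\la$. Then $\hat\psi=O(\rho^4)$. Since $\eta_1$ and $\eta_2$ are divergence free, $(a,b)$ are the polar components of a smooth form.

The right-hand side of the first line of \eqref{Shat} is $\rho^2$ times the tangential part of a smooth form. Applying $[(\vt+\la)(\vt+\la+1)]^{-1}\rho^{-2}$ therefore turns that line into $a=\mc K_d(\la)a$, where $\mc K_d(\la)$ is bounded on $\mc X_d$ and analytic in $\la$.

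By \eqref{eta}, isomorphisms tending to the identity identify $\mc X_d$ with the space defined by $a_2\in W^1\oplus W^2$. Then $\mc K_d\to\mc K_\infty$ in norm, uniformly in $\la$. The operator $\mc K_\infty(\la)$ is compact, since it gains a factor $1/j$ in the $j$-th coefficient. By the above, $1-\mc K_\infty$ is singular at $0$ and invertible at $\frac14$. The analytic Fredholm theorem makes it invertible on all small circles about $0$.

If $1-\mc K_d$ were invertible inside such a circle for arbitrarily large $d$, the maximum principle would bound $(1-\mc K_d(0))^{-1}$ uniformly, which is impossible. For large $d$ these operators are Fredholm of index zero. Hence there are $\la_d\to0$ at which they have a kernel. This yields an eigenmode $\mf a$, analytic for $r<\sqrt m\,|t|$. By Lemma \ref{Lem:Comp} we can normalize it so that $a$ converges to \eqref{Null}.

\emph{Step 2: a Green identity.} We return to the unscaled variables, and write $D$ and $F$ for the derivative and curvature of $A^*$. Recall that
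\[
(\mc E'\mf a)_\nu=D^\mu D_\mu\mf a_\nu-D_\nu D^\mu\mf a_\mu-2[F_{\mu\nu},\mf a^\mu].
\]
Let $\mf c_\nu:=(Mx)^iF_{i\nu}$. Then $x^\nu\mf c_\nu=0$ and $D^\nu\mf c_\nu=0$. Up to an infinitesimal gauge transformation, $\mf c$ is the Lie derivative of $A^*$ along $Mx$. The Lie derivative of the inverse metric along $Mx$ is $-2M$, so differentiating \eqref{YM} gives
\[
\mc E'\mf c=2\mf z,\qquad\mf z_\nu:=M^{ij}D_iF_{j\nu}.
\]
Let $h=r^2-t^2$ and $s=\la_d-d+3$. The form $\tilde{\mf a}=h^{s/2}\mf c$ again has zero covariant divergence. Using $\Box h^{s/2}=s(s+d-1)h^{s/2-1}$ and $x^\mu D_\mu\mf c_\nu=-\mf c_\nu$, we get
\[
\mc E'\tilde{\mf a}=h^{s/2}\big(2\mf z+s\la_d\,h^{-1}\mf c\big).
\]

The operator $\mc E'$ is formally symmetric and $\mc E'\mf a=0$. So $\mf a^\nu\cdot(\mc E'\tilde{\mf a})_\nu=\partial_\mu j^\mu$, where $j$ is bilinear in $\mf a,\tilde{\mf a}$ and homogeneous of degree $-d$. After integration over $\theta$, homogeneity turns the divergence into $\partial_t(j^0-tj^r/r)$.

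We fix $r=\sqrt m$ and continue this identity analytically to the line $\Re t=-1$. There $|\rho|\leq1$ and $\Re h>0$, and $j=O(|t|^{-d})$ at infinity. Integrating along the line gives
\begin{equation}\label{Green}
\int_{\Re t=-1}\Big(1-\frac{t^2}m\Big)^{s/2}\Big[2\langle\mf a,r^2\mf z\rangle+\frac{s\la_d}{1-t^2/m}\langle\mf a,\mf c\rangle\Big]dt=0.
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is the bilinear $L^2(\Sp)$ pairing of the polar components. Time components do not enter, because $\mf a_0=0$.

\emph{Step 3: the limit.} We have $\vt\chi=2\chi-2\chi^2/\alpha_d$ and
\[
F_{jk}=f_1\,e_j\wedge e_k+f_2\,(x_j\,x\wedge e_k-x_k\,x\wedge e_j),\qquad r^2f_1=1-w^2,\quad r^4f_2=\vt\chi-1+w^2,
\]
in Cartesian coordinates. From this, the spatial parts of $\mf c$ and $\mf z$ are
\[
\mf c=f_1\eta_1+f_2(\eta_3-\eta_4),\qquad\mf z=r^{-4}(\zeta_1\eta_1+\zeta_2\eta_2)+r^{-6}\zeta_3(\eta_3-\eta_4),
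\]
where
\[
\zeta_1=3w\,\vt\chi-3\chi(1+w),\qquad\zeta_2=\chi w(1+w)-\vt\chi,\qquad\zeta_3=(\vt-4+\chi)(r^4f_2).
\]
By \eqref{eta}, \eqref{Null} and $b=O(m^{-1/2})$,
\begin{align*}
m^{-1/2}\langle\mf a,\mf c\rangle&\to\chi(1-w^2)=\alpha^2(2y^2-\alpha y^3),\\
m^{-1/2}\langle\mf a,r^2\mf z\rangle&\to\chi(\zeta_1+\zeta_2)=-\alpha^2\big((6\alpha+4)y^3-\alpha(\alpha+6)y^4\big),
\end{align*}
boundedly on the line, where $y=(1+\beta t^2)^{-1}$. The weight $(1-t^2/m)^{s/2}$ tends to $e^{t^2/2}$ and is $O(|t|^{-2})$ uniformly in $d$, so dominated convergence applies.

Let $I[f]=(i\sqrt{2\pi})^{-1}\int_{\Re t=-1}e^{t^2/2}f\,dt$. Then $I[1]=1$, and integration by parts gives $I[t^{-2n}]=1/(2n-1)!!$. Since $|\beta t^2|\geq\beta>1$ on the line, we may expand $y^n$ in powers of $t^{-2}$, and we find $I[y^n]=\mu_n$. Now \eqref{Green} yields $s\la_d\to\omega_*$. As $s/d\to-1$, the lemma follows.
\end{proof}

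\begin{proof}[Proof of Proposition \ref{Prop:Spec}]
Let $n_\ell$ be the number of conditions in Lemma \ref{Lem:Limit}. Thus $n_\ell=1,2,1$ for $|\ell|=0,1,2$, and $n_\ell=0$ otherwise. We claim that for some $\delta>0$ and all large $d$, every type $\ell$ occurs at most $n_\ell$ times in the spectral subspace for $\Re\la\geq-\delta$.

If not, there are sequences $d\to\infty$ and $\delta\to0$, types $\ell$, and $\mc S$-invariant spaces of modes of type $\ell$ that have dimension $N=n_\ell+1\leq3$ and spectrum in $\Re\la\geq-\delta$. Each such space contains a nonzero mode satisfying the $n_\ell$ linear conditions of Lemma \ref{Lem:Limit}. Lemma \ref{Lem:Comp} produces a nonzero admissible solution of \eqref{Lim} with the same property. This contradicts Lemma \ref{Lem:Limit} and proves the claim.

The symmetry modes contain the types $(0)$, $(1)$ and $(1,1)$ exactly $1$, $2$ and $1$ times. They therefore exhaust these types. The only remaining type is $(2)$, and it is exhausted by the eigenvalue $\la_d$ of Lemma \ref{Lem:Quad}. By uniqueness $\la_d$ is real, and we set $\omega_d:=-\la_d$.
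\end{proof}

\subsection{Estimates of the linear flow}\label{Sec:Lin}
Fix $d\geq d_0$, $k\geq k_0(d)$ and $\omega<\omega'<\omega_d$. We write $\|\cdot\|$ for the norm of $\mc H^k$, and $\mb S^p$ for the semigroup generated by $\mb L_p$.

\begin{proposition}\label{Prop:Lin}
For small $p$ there are projections $\mb P_p$ onto the span of the symmetry modes that commute with $\mb S^p$ and are Lipschitz in $p$. Uniformly in $p$ and $\tau\geq0$,
\[
\|\mb S^p(\tau)(1-\mb P_p)\|\lesssim e^{-\omega'\tau},\qquad\|\mb S^p(-\tau)\mb P_p\|\lesssim1,
\]
where $\mb S^p(-\tau)$ denotes the inverse of $\mb S^p(\tau)$ on $\rg\mb P_p$.
\end{proposition}

\begin{proof}
By Lemma \ref{Lem:Ess} and Proposition \ref{Prop:Spec}, the circle $|z|=e^{-\omega'}$ lies in the resolvent set of $\mb S^0(1)$, and the spectral subspace for its exterior is spanned by the symmetry modes. By Duhamel's formula, $\mb S^p(1)$ is Lipschitz in $p$ in operator norm. Hence its resolvent is uniformly bounded on the circle, and its exterior spectral projection $\mb P_p$ is Lipschitz and of constant rank. Cauchy's formula for $\mb S^p(1)^n(1-\mb P_p)$ gives the first bound. The symmetry modes lie in $\rg\mb P_p$, and by their number they form a basis of it. Their eigenvalues are $0$ and $1$, which gives the second bound.
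\end{proof}

\subsection{Contraction scheme}\label{Sec:Contr}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Put $E=\partial_tA$ and $B_{ij}=F_{ij}$ at $t=0$, and let $\mb q=(T-1,X,p)$. The function $\Phi=\Psi-\Psi_p$ has to solve $\partial_\tau\Phi=\mb L_p\Phi+\mb N(\Phi)$ with data
\[
\mb u(\mb q)=(TA,T^2E,T^2B)(0,X+T\,\cdot\,)-\Psi_p.
\]
These depend continuously on $\mb q$. For the unperturbed data the first term equals $U^0(-1/T,X/T+\cdot\,)$. Hence, by Taylor's formula,
\begin{equation}\label{Data}
\mb u(\mb q)=\mb G\mb q+O(|\mb q|^2+\varepsilon),
\end{equation}
where $\mb G$ is a linear isomorphism onto the real span of the symmetry modes at $p=0$.

Consider the equation
\begin{multline*}
\Phi(\tau)=\mb S^p(\tau)(1-\mb P_p)\mb u(\mb q)+\int_0^\tau\mb S^p(\tau-s)(1-\mb P_p)\mb N(\Phi(s))\,ds\\
-\int_\tau^\infty\mb S^p(\tau-s)\mb P_p\mb N(\Phi(s))\,ds.
\end{multline*}
We have $\|\mb N(\Phi)-\mb N(\tilde\Phi)\|\lesssim(\|\Phi\|+\|\tilde\Phi\|)\|\Phi-\tilde\Phi\|$. By Proposition \ref{Prop:Lin}, the right-hand side is therefore a contraction on a small ball for the norm $\sup_{\tau\geq0}e^{\omega\tau}\|\Phi(\tau)\|$. Its fixed point is real, depends continuously on $\mb q$, and satisfies $\|\Phi(\tau)\|\lesssim(|\mb q|+\varepsilon)e^{-\omega\tau}$. It solves the evolution equation with data $\mb u(\mb q)-\mb C(\mb q)$, where
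\[
\mb C(\mb q)=\mb P_p\mb u(\mb q)+\int_0^\infty\mb S^p(-s)\mb P_p\mb N(\Phi(s))\,ds\in\rg\mb P_p.
\]

By \eqref{Data}, $\mb q-\mb G^{-1}\mb P_0\mb C(\mb q)=O(|\mb q|^2+\varepsilon)$. For a suitable $C$ and small $\varepsilon$, this continuous map sends the ball $|\mb q|\leq C\varepsilon$ into itself. Brouwer's theorem gives a $\mb q$ in the ball with $\mb P_0\mb C(\mb q)=0$. Since $\mb P_0$ is injective on $\rg\mb P_p$, we have $\mb C(\mb q)=0$.

We have thus found a smooth solution of \eqref{Sys} with the given data on the cone $|x-X|\leq2(T-t)$, $0\leq t<T$, and it satisfies $\|\Phi(\tau)\|\lesssim\varepsilon e^{-\omega\tau}$. Undoing the scaling gives (2).

It remains to extend the solution to $\Omega_{T,X}$. Take a point of $\Omega_{T,X}$ with $\varrho\leq T/2$. Move $(T,X)$ to the origin and dilate by $1/(2\varrho)$. The point then lies in the compact set
\[
\{(t,x):t\leq\kappa|x|,\ |t|+|x|=\tfrac12\}.
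\]
Its backward lightcone meets $t=-1$ inside $\overline{\B^d_{3/2}}$. On a slightly larger cone, $U^p$ is smooth with uniform bounds for $t\geq-1$, because $\kappa<1$. At $t=-1$ our solution differs from $U^p$ by $O(\varepsilon\varrho^\omega)$ in $H^k(\B^d_2)$. The $H^k$ energy inequality for \eqref{Sys} on the larger cone and Gronwall's inequality continue the solution up to the given point, with a difference of the same order. Sobolev embedding gives (3) there.

Points with $\varrho\geq T/2$ are treated in the same way, starting from $t=0$. The local solutions agree on overlaps by uniqueness in backward lightcones. By \eqref{Constr} they satisfy the constraints, so they solve \eqref{YM}. This proves (1) and (3).
\end{proof}

\section{New self-similar solutions in dimension five}\label{Sec:Five}

\noindent Now $d=5$ and $\rho=-r/t$, so that
\[
w=\frac{5(1-\rho^2)}{5+3\rho^2}
\]
vanishes exactly on the lightcone. By \eqref{Polar}, a connection $\ms A(\rho)$ with $\ms b=0$ solves \eqref{YM} if and only if
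\begin{equation}\label{ODE}
(1-\rho^2)(\rho^2\ms A')'=d_{\ms A}^*F_{\ms A}
\end{equation}
and $d_{\ms A}^*\ms A'=0$. For $\rho<1$ these are the Yang-Mills equations on hyperbolic space in the Klein model. Eq.~\eqref{ODE} implies $(\rho^2d_{\ms A}^*\ms A')'=0$. So the second condition is automatic when $\ms A$ and $\rho\ms A'$ stay bounded in $C^1(\Sp^4)$ as $\rho\to0$.

At $\rho=1$, smoothness forces $\ms A(1)$ to be a Yang-Mills connection on $\Sp^4$. We first choose a curve of these through $\Theta$, using the classical construction of \cite{AHS78}. Let $f=-\log(1+s\theta_5)$. The round metric multiplied by $e^{2f}$ has constant curvature $1-s^2$. Its Levi-Civita connection corresponds to $\Theta+d\theta\wedge\nabla f$, with curvature $(1-s^2)e^{2f}e_j\wedge e_k$. We split $\mf h=\mf h_+\oplus\mf h_-$ into its self-dual and anti-self-dual ideals and deform only the first:
\[
\ms B(s):=\Theta+(d\theta\wedge\nabla f)_+.
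\]
The $\mf h_+$ part of the curvature of $\ms B(s)$ is self-dual, and the $\mf h_-$ part is anti-self-dual. So $\ms B(s)$ is Yang-Mills. For a constant $C_0\neq0$,
\begin{equation}\label{Pont}
\tr(F_{\ms B}\wedge F_{\ms B})=C_0\big((1-s^2)^2e^{4f}-1\big)\mathrm{vol}=\big(-4C_0s\,\theta_5+O(s^2)\big)\mathrm{vol}.
\end{equation}
Call a form \emph{finite} if it involves only finitely many $SO(5)$-types. The Taylor coefficients of $\ms B(s)$ are polynomial in $\theta$, hence finite.

\begin{lemma}\label{Lem:Dir}
Let $W$ be a finite sum of isotypic spaces of $\mf g$-valued 1-forms on $\Sp^4$. Let $S\colon(0,3]\to W$ be analytic with $S=O(\rho)$, and let $a_*\in W$ satisfy $\ms J_0a_*+S(1)=0$. Then
\begin{equation}\label{LinODE}
(1-\rho^2)(\rho^2a')'=\ms J_wa+S
\end{equation}
has an analytic solution on $(0,3]$ such that $a(1)=a_*$ and $a,\rho a'$ are bounded.
\end{lemma}

\begin{proof}
At $\rho=0$ the exponents $j$ are determined by $j(j+1)\in\sigma(\ms J_1)$, and $\ms J_1=d^*d\geq0$. So the solutions on $(0,1)$ with $a,\rho a'$ bounded near $0$ form an affine space of dimension $\dim W$.

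At $\rho=1$ the exponents are $0$ and $1$. Each solution has the form $a_1+a_2\log(1-\rho)$ with $a_1,a_2$ analytic. Here $a_2$ solves the homogeneous equation, $a_2(1)=0$, and $a_2'(1)$ is a multiple of $\ms J_0a(1)+S(1)$. Hence $a(1)$ exists, and $a$ is analytic across $\rho=1$ when $\ms J_0a(1)+S(1)=0$.

It remains to show that $a\mapsto a(1)$ is injective. Let $S=0$ and $a(1)=0$. Then $a/w$ is smooth at $\rho=1$. We pair \eqref{LinODE} with $a/(1-\rho^2)$ and integrate by parts, using \eqref{J} and
\[
(1-\rho^2)(\rho^2w')'=-3w(1-w^2).
\]
The boundary terms vanish, and we obtain
\[
\int_0^1\Big(\rho^2w^2\|(a/w)'\|^2+\frac{\|d_wa\|^2+(1-w^2)(a,(\Sigma+3)a)_{L^2}}{1-\rho^2}\Big)d\rho=0.
\]
We have $0<w<1$ on $(0,1)$. By \eqref{Table}, $\Sigma+3\geq0$, and its kernel consists of the multiples of $\Theta$. Hence $a=\gamma\Theta$ for a scalar function $\gamma$, and $d_wa=0$. The $\mf h$ component of $d_w(\gamma\Theta)$ is $2w\gamma\,e_j\wedge e_k$, so $\gamma=0$.
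\end{proof}

\begin{lemma}\label{Lem:Formal}
Eq.~\eqref{ODE} has a formal solution $\ms A=(1-w)\Theta+\sum_{n\geq1}s^n\ms A_n$ such that each $\ms A_n$ is a smooth 1-form on $\overline{\B^5_3}$ without radial component, and $\ms A(1)$ is a formal gauge transform of $\ms B(s)$.
\end{lemma}

\begin{proof}
Suppose that $\ms A_1,\dots,\ms A_{n-1}$ have been constructed and are finite and analytic in $\rho\in(0,3]$. Suppose also that $\ms A(1)\equiv\ms B$ modulo $s^n$, after a formal gauge transformation of $\ms B$ with finite coefficients.

At order $s^n$, Eq.~\eqref{ODE} has the form \eqref{LinODE}, where $S$ is finite, analytic and $O(\rho)$. Since $\ms B$ is Yang-Mills, its coefficient $\ms B_n$ satisfies $\ms J_0\ms B_n+S(1)=0$. Lemma \ref{Lem:Dir} gives a solution $a$ with $a(1)=\ms B_n$. The condition $d_{\ms A}^*\ms A'=0$ then holds at order $s^n$ as well.

We remove the possible singularity of $a$ at the origin by a gauge transformation. The Cartesian components of $a$ are $O(\rho^{-1})$, with gradient $O(\rho^{-2})$, so $a\in H^1(\B^5_{1/2})$. Away from the origin, $a$ solves the linearized Yang-Mills equation on hyperbolic space, with a source that is smooth on the whole ball. A point has zero capacity, so the equation holds weakly across the origin.

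Solve $D^*D\phi=D^*a$ on $\B^5_{1/2}$ with zero boundary values, using the hyperbolic metric and the background connection. Then $\phi$ is finite and smooth away from the origin. The form $a-D\phi$ is in the Coulomb gauge, so it is smooth by elliptic regularity.

Next we cut off $\phi$ radially, and we add to it the radial primitive of the resulting smooth form $a-D\phi$. This produces a finite $\phi_n$ such that $\ms A_n:=a-D\phi_n$ is smooth on $\overline{\B^5_3}$ and has no radial component. Since $a$ has none either, $\phi_n$ does not depend on $\rho$. Thus passing from $a$ to $\ms A_n$ is the gauge transformation $\exp(-s^n\phi_n(\theta))$, which preserves \eqref{ODE}. We apply it to $\ms B$ too, and this closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Five}]
We may assume that $k$ is large, and we work in the real space $\mc H^{k+1}$. Lemma \ref{Lem:Formal} provides a formal solution $\hat\Phi=\sum_{n\geq1}s^n\Phi_n$, with smooth coefficients, of the static equation
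\[
\mb L\Phi+\mb N(\Phi)=0.
\]
Let $\mb P$ be the Riesz projection of $\mb L$ at $0$, which has finite rank by Lemma \ref{Lem:Ess}. By the analytic implicit function theorem, the $(1-\mb P)$ part of the equation is uniquely solved near zero by $\Phi=\eta+h(\eta)$, where $\eta=\mb P\Phi$. The same uniqueness holds for formal series. Hence $\mb P\hat\Phi$ is a formal solution of the finite-dimensional analytic system
\[
\mb L\eta+\mb P\mb N(\eta+h(\eta))=0.
\]
Artin's theorem \cite{Art68} states that a formal solution without constant term of a finite system of real analytic equations agrees, to any prescribed order, with a convergent solution. We obtain an analytic curve $\Psi(s)=\Psi_0+s\Phi_1+O(s^2)$ of static solutions of \eqref{Evol}.

These are smooth. Indeed, $\partial_j\Psi$ is an eigenfunction of $\mb L_0+\mb F'(\Psi)$ with eigenvalue $1$. If $\Psi\in\mc H^n$, then Lemma \ref{Lem:Ess}, applied in $\mc H^{n-2}$ and $\mc H^{n-1}$, gives $\partial_j\Psi\in\mc H^n$, and we can iterate.

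Each $\Psi(s)$ defines a self-similar solution of \eqref{Sys}. Its constraint quantities tend to zero as $t\to-\infty$, so they vanish by \eqref{Constr}. This is the solution $A^{(s)}$. On the sphere $\{t=-1,\ r=1\}$, its form $\tr(F\wedge F)$ agrees with \eqref{Pont} up to $O(s^2)$. It is therefore nonzero for small $s\neq0$.

Finally, suppose that the conclusion of Theorem \ref{Thm:Main}, with $\kappa=\frac12$, held for $A=A^{(s)}(t-1,x)$ with small $s\neq0$. Assume first that $(T,X)\neq(1,0)$. If $1-T\leq|X|/2$, then $(1,0)\in\Omega_{T,X}$, although the curvature is unbounded on the axis below this point. If $1-T>|X|/2$, then $A$ is smooth at $(T,X)$, contrary to (3). So $(T,X)=(1,0)$. Now (3) and self-similarity force $A^{(s)}=A^p$. This is impossible, since $\tr(F^p\wedge F^p)=0$.
\end{proof}

\end{document}
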